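\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathrm B}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\title{Log-concave sampling and convex optimization in almost linear memory and quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from a log-concave density proportional to $e^{-U}$ on $\R^d$, given evaluations of $U$. Markov chains such as the Unadjusted Langevin Algorithm keep one point in memory, and their cost is polynomial in the condition number $\kappa$. The known methods whose cost is polynomial in $d$ and $\log\kappa$ store a $d\times d$ matrix. We show that the two advantages can nearly be combined. For every $\delta>0$, one can sample in total variation with $d^{1+\delta}\operatorname{polylog}(d\kappa)$ bits of memory in time $(d+\log\kappa)^{O(\log\log\kappa)}$. No smoothness is required. The same bounds, with $1/\varepsilon$ in place of $\kappa$, hold for minimizing a Lipschitz convex function to accuracy $\varepsilon$. The polynomial dependence on $1/\varepsilon$ which is known to be necessary at this memory for feasibility problems is therefore not necessary for convex optimization.
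\end{abstract}

\section{Introduction}

Let $\pi$ be a probability measure on $\R^d$ with density proportional to $e^{-U}$, where $U$ is convex. One of the simplest ways to sample from $\pi$ is the Unadjusted Langevin Algorithm (ULA),
\[
X_{k+1}=X_k-\gamma\nabla U(X_k)+\sqrt{2\gamma}\,Z_{k+1},
\]
where the $Z_k$ are independent standard Gaussian vectors. Dalalyan \cite{Da} and Durmus and Moulines \cite{DM} gave explicit total variation bounds for it. If $U$ is strongly convex and smooth with condition number $\kappa$, these bounds require $\tilde O(d\kappa^2)$ steps at fixed accuracy.

Much better rates are now available. ULA itself needs about $\kappa\sqrt d$ steps in Wasserstein distance \cite{PW}, and $\tilde O(\kappa^{1/2}d^{1/4})$ gradients suffice from a warm start \cite{CCLZ}. For $\kappa=2$, the exponent of $d$ can be made arbitrarily small \cite{OAI}. For large $\kappa$, however, a power of $\kappa$ remains in the bounds for such local methods. It can be removed by \emph{rounding} the target, that is, by learning a linear change of variables \cite{LV,JLLV,LPST}. The cost is then polynomial in $d$ and $\log\kappa$, but $d^2$ numbers must be stored. It is natural to ask whether a power of $\kappa$ is the price of the small state which makes Markov chains usable in high dimension.

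In optimization, the same alternative holds between gradient descent and cutting-plane methods, and Woodworth and Srebro \cite{WS} asked for the trade-off between memory and queries. The optimal number of queries cannot be reached with small memory \cite{MSSV,CP}. For the feasibility problem, where the oracle returns separating hyperplanes and no function values, Blanchard \cite{Bl} proved much more. For $\delta<1/4$ and $\varepsilon\ge\exp(-d^{o(1)})$, randomized algorithms with $d^{1+\delta}$ bits need $d^{-2\delta}\varepsilon^{-2(1-4\delta)+o(1)}$ queries, so gradient descent is essentially optimal. On the positive side, the recursive cutting-plane method of \cite{BZJ} needs $\exp(\tilde O(d^{1-\delta}))$ queries at this memory. To our knowledge, the smaller of this quantity and a power of $1/\varepsilon$ was the best bound known.

We prove that neither sampling nor convex optimization has to pay such a power. With $\tilde O(d^{1+\delta})$ bits, both problems can be solved in time quasi-polynomial in $d$ and $\log\kappa$, respectively $\log(1/\varepsilon)$. If $\kappa=d^A$, the time is $d^{O(\log A)}$ instead of $d^{O(A)}$. We do not reach polynomial time, and we have no matching lower bound. The constants in the exponents are large, so the gain only appears when $\kappa$ exceeds a large power of $d$.

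The idea is the following. A rounding matrix is determined by about $d$ gradients, but the $d$ points at which they are taken occupy as much space as the matrix. We show that a single well-chosen vector allows many independent gradients to be recomputed cheaply. This vector minimizes a randomly tilted average of random translates of the function. The gradients obtained in this way are weak, and only reduce $\kappa$ to $\kappa^{1-c}$. Finding the vector is also a problem of condition number at most $\kappa^{1-c}$. The recursion therefore has depth $O(\log\log\kappa)$.

Several auxiliary devices are known. We use modular arithmetic for linear algebra in small space (see \cite{LNY} for stronger results), rank-revealing selection \cite{GE}, finite differences at random points \cite{LSV}, and optimization through approximate centroids \cite{BV}.

Section~2 treats the abstract problem of rounding a norm. Section~3 applies it to optimization and to several classes of densities. Most proofs are in Section~4. Section~5 contains the result on gradients of convex functions which drives the recursion, and which may be useful elsewhere.

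\subsection*{Notations and conventions}

The Euclidean norm is $|\cdot|$, its closed unit ball is $\B$, and $\Pi_N$ is the orthogonal projection onto a subspace $N$. The gauge of a convex body $K$ containing $0$ in its interior is $\|\cdot\|_K$. We fix $\delta\in(0,1)$. The positive constants $C,c,n_0$ depend only on $\delta$, and $C,c$ may change from line to line. We set
\[
\T(n,R)=n^{\log(2+\log R/\log n)},
\]
and note that $\T(n,R)\le nR$.

An \emph{oracle} for a function $F$ receives a dyadic point $x$ and an integer $b$, and returns a dyadic number within $2^{-b}$ of $F(x)$. The same question always receives the same answer. \emph{Time} counts elementary steps and oracle calls. \emph{Memory} counts all bits of workspace, including questions and answers. As in \cite{MSSV}, random bits lie on a read-only tape which is not counted; Remark~\ref{rem:tape} explains how to dispense with it. Each randomized subroutine receives an unused part of the tape. A sampler outputs a small dyadic cube, which stands for a uniform point of that cube.

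\section{General results on rounding in small memory}

In this section $n\ge n_0$ is an upper bound on all dimensions, and $\ell\le n^2$ is an integer which controls precision and failure probabilities. We consider the following assumption.

\medskip\noindent\textbf{L1}$(R)$. \emph{$f$ is a norm on $\R^p$, $p\le n$, given by an oracle. It satisfies $R^{-1}|x|\le f(x)\le|x|$ for all $x$, and $\log_2(nR)\le\ell$.}
\medskip

Matrices will never be stored. A matrix is \emph{implicit} if a deterministic procedure, with access to some stored data, the tape and the oracle, returns any entry to a requested precision. It is \emph{dyadic} if its entries are by definition the outputs of such a procedure at a fixed precision. These outputs are reproducible, so dyadic matrices can be manipulated exactly.

We deal with precision once and for all. The vectors and matrices below have entries bounded by $2^{C\ell}$, and the changes of variables have singular values at least $2^{-C\ell}$. An oracle handed to a recursive call can thus be evaluated to $b$ bits from $b+C\ell$ bits of the oracle one level up. The recursion has depth at most $C\log\ell$, so $b\le C\ell\log\ell$ throughout. Random real numbers are read from the tape to the precision required. A run which exceeds its budget is stopped and counted as a failure.

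We need two standard tools.

\begin{lemma}\label{lem:la}
Let $A$ be a dyadic matrix with at most $n$ rows and columns and $b$-bit entries, where $\log_2 n\le b\le n^3$. Counting the evaluation of an entry as one step, each of the following takes time $n^C$ and memory $Cnb$:
\begin{enumerate}
\item[(a)] computing exactly a minor of $A$ or of $AA^\top$;
\item[(b)] computing $b$ bits of an entry of $A^{-1}$, if $A$ is invertible, or of a fixed matrix $P$ with $P^\top P=A^{-1}$, if $A$ is positive definite;
\item[(c)] computing $b$ bits of an entry of fixed orthonormal bases of the row space and the kernel of $A$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:walk}
Let $K\subset\R^p$, $p\le n$, be a convex body with $\B\subset K\subset D\B$, given by an oracle for its gauge, and let $|a|\le1$. One can sample from the density proportional to $e^{-\langle a,x\rangle}\one_K(x)$, within $2^{-\ell}$ in total variation, in time $(nD)^C$ and memory $Cn(\ell+\log(nD))$.
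\end{lemma}

\begin{proof} See Sections 4.1 and 4.2. \end{proof}

For $\rho\ge1$, let $s(f,\rho)$ be the largest dimension of a subspace on which $f\ge|\cdot|/\rho$. It counts the directions in which $f$ is within a factor $\rho$ of its upper bound. The next proposition splits off most of these directions.

\begin{proposition}\label{prop:split}
Assume {\bf L1}$(R)$. Let $\rho$ be a power of two with $n^{100}\le\rho\le R^{1/50}$, and let $s_0\in(0,n]$ be a known upper bound on $s(f,\rho^8)$. One can construct a subspace $N$ such that
\begin{equation}\label{eq:split}
\dist(x,N)\le\rho^8f(x)\quad\text{for all }x,
\qquad s(f|_N,\sqrt\rho)\le n^{-\delta}s_0 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] $N$ has an implicit orthonormal basis described by $Cn^{1+\delta}\ell$ bits. Evaluating an entry takes time $n^C$ and involves no recursive call.
\item[(b)] The construction uses $n^C$ steps, $n^C$ calls to Theorem~\ref{thm:round}, and $n^C$ evaluations of entries of the matrices which these calls return. It stores $Cn^{1+\delta}\ell$ bits and one such matrix at a time. Each call concerns a norm which satisfies {\bf L1}$(\rho^{22})$ and can be evaluated in time $n^C$.
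\item[(c)] Apart from failures of these calls, the failure probability is at most $n^C2^{-\ell}$.
\end{enumerate}
\end{proposition}

\begin{proof} See Section 5.2. \end{proof}

The essential point is (a). The subspace is expensive to find, but once it is found, the cost of using it does not grow with $\rho$.

\begin{theorem}\label{thm:round}
Assume {\bf L1}$(R)$. With probability at least $1-\T(n,R)^C2^{-\ell}$, one can construct an implicit $p\times p$ matrix $M$ such that
\[
|Mx|\le f(x)\le n^2|Mx|\qquad\text{for all }x\in\R^p .
\]
The construction, and each evaluation of an entry to $O(\ell)$ bits, take time $\T(n,R)^C$ and memory $Cn^{1+\delta}\ell^2$.
\end{theorem}

\begin{proof}
Let $J=\lfloor1/\delta\rfloor+1$. Let $\sigma$ be the largest power of two such that $\sigma^{100\cdot16^{J-1}}\le R$.

Suppose first that $\sigma<n^{50}$, so that $R\le n^C$. Let $K$ be the unit ball of $f$ and $\Sigma$ the covariance matrix of the uniform law on $K$. By \cite[Theorem 4.1]{KLS},
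\[
\Sigma^{1/2}\B\subset K\subset(n+1)\Sigma^{1/2}\B .
\]
In particular $\Sigma\succeq(n+1)^{-2}I$. Draw $n^C$ points with Lemma~\ref{lem:walk}. By Hoeffding's inequality, their empirical second moment matrix satisfies $\Sigma/2\preceq\hat\Sigma\preceq2\Sigma$, except with probability $n^C2^{-\ell}$. An entry of $\hat\Sigma$ is recomputed by running the sampler again on the same part of the tape. Take $P^\top P=\hat\Sigma^{-1}$ from Lemma~\ref{lem:la}. Then $M=P/(4n)$ has the required property.

Suppose now that $\sigma\ge n^{50}$. Put $\rho_j=\sigma^{2\cdot16^{J-j}}$ for $1\le j\le J$, so that $\rho_1^{50}\le R$ and $\rho_{j+1}^8=\sqrt{\rho_j}$. Set $N_0=\R^p$. For $j=1,\dots,J$, apply Proposition~\ref{prop:split} to $f|_{N_{j-1}}$, written in the orthonormal basis of $N_{j-1}$, with $\rho=\rho_j$ and $s_0=n^{1-(j-1)\delta}$. Call the result $N_j$. Each application provides the hypothesis of the next one.

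Let $N=N_J$. Since $s(f|_N,\sigma)\le n^{1-J\delta}<1$,
\begin{equation}\label{eq:soft}
f(x)\le|x|/\sigma\qquad\text{for all }x\in N .
\end{equation}
Let $x_j=\Pi_{N_j}x$. By \eqref{eq:split}, $|x_{j-1}-x_j|\le\rho_j^8f(x_{j-1})$, and hence $f(x_j)\le(1+\rho_j^8)f(x_{j-1})$. Summing over $j$ gives
\begin{equation}\label{eq:stiff}
\dist(x,N)\le f(x)\prod_{j=1}^J(1+\rho_j^8)\le\rho_1^{10}f(x)\le(R/\sigma)f(x).
\end{equation}
Let $Q=(\Pi_{N^\perp}+\sigma\Pi_N)/2$. By \eqref{eq:soft}, $f(Qy)\le|y|$. By \eqref{eq:stiff} and {\bf L1}$(R)$,
\[
f(Qy)\ge\frac{\sigma}{2R}\max\big(|\Pi_{N^\perp}y|,|\Pi_Ny|\big)\ge\frac{\sigma}{3R}|y| .
\]
So $f\circ Q$ satisfies {\bf L1}$(R^{1-c})$. Round it recursively, obtaining $M'$, and return $M=M'Q^{-1}$.

It remains to count. Since $J$ is a constant, the entries of $Q$ and $Q^{-1}$ cost time $n^C$. Also $\rho_j^{22}\le R^{1/2}$. Hence every recursive call concerns a norm which satisfies {\bf L1}$(R^{1-c})$ and whose oracle costs time $n^C$. If $\tau(R)$ bounds the time of both construction and evaluation, then
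\[
\tau(R)\le n^C\,\tau(R^{1-c}).
\]
The first case is reached at depth at most $C\log(2+\log R/\log n)$. This gives the time bound and, by a union bound, the failure probability.

The depth is at most $C\log\ell$. A returned matrix is thus described by $Cn^{1+\delta}\ell\log\ell$ bits, and each active call holds at most one. An evaluation passes through $C\log\ell$ nested procedures, each using $Cn\ell\log\ell$ bits. The total is at most $Cn^{1+\delta}\ell\log^2\ell$.
\end{proof}

\section{Consequences for optimization and sampling}

\subsection{Lipschitz convex functions}

Let $V$ be convex and $1$-Lipschitz on the unit ball of $\R^p$, $p\le n$. Write $V^\star$ for its minimum and $K_t=\{x\in\B:V(x)\le t\}$.

\begin{proposition}\label{prop:level}
Let $h\in(0,1)$ with $\log_2(20n^2/h)\le\ell$. One can find a number $t$, a point $x_0$ and an implicit matrix $M$ such that
\begin{equation}\label{eq:level}
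V(x_0)+h\le t\le V^\star+10nh,
\qquad n^{-2}\B\subset M(K_t-x_0)\subset5n\B .
\end{equation}
This takes $n^C$ steps, $n^C$ calls to Theorem~\ref{thm:round}, and $n^C$ evaluations of entries of the returned matrices. It stores $Cn\ell$ bits and one such matrix at a time. Each call concerns a norm which satisfies {\bf L1}$(20n/h)$ and can be evaluated in time $n^C$. Apart from failures of these calls, the failure probability is at most $n^C2^{-\ell}$.
\end{proposition}

\begin{proof} See Section 4.3. \end{proof}

\begin{theorem}\label{thm:opt}
Let $V$ be convex and $1$-Lipschitz on the unit ball of $\R^d$. Let $\varepsilon\in(0,1/2)$ and $n=n_0+d+\lceil\log(1/\varepsilon)\rceil$. With probability at least $1-\varepsilon$, one can find $x$ with $V(x)\le V^\star+\varepsilon$ in time $\T(n,1/\varepsilon)^C$ and memory $Cd^{1+\delta}\log^4(d/\varepsilon)$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:level} with $h=\varepsilon/(10n)$, and return $x_0$. Take $\ell=\lceil C_1\log(n/\varepsilon)\rceil$. Since $\T(n,R)\le nR$, the failure probability is at most $\varepsilon$ if the constant $C_1$ is large enough. We have $\ell\le n^2$ if $n_0$ is large enough. The bounds follow from Theorem~\ref{thm:round}.
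\end{proof}

In particular, the lower bound of \cite{Bl} does not extend from feasibility problems to convex minimization.

\subsection{Log-concave densities}

We now assume only convexity and crude growth bounds.

\medskip\noindent\textbf{H1}$(R)$. \emph{$U:\R^d\to\R$ is convex and given by an oracle, $R\ge2$ is known, and for all $x$,}
\[
R^{-1}|x|-R\le U(x)\le R(1+|x|^2).
\]

This covers the log-concave class of \cite[Section 3.2]{DM}. There $\nabla U$ is $L$-Lipschitz, and $U(x)-U(x^\star)\ge\eta|x-x^\star|$ outside a ball of radius $M_\eta$ around the minimizer $x^\star$. Then $U-U(0)$ satisfies {\bf H1}$(R)$ with $R$ polynomial in $L$, $1/\eta$, $M_\eta$ and $|x^\star|$. Non-smooth potentials are covered as well, for example the gauge of any convex body with $\B\subset K\subset R\B$.

\begin{theorem}\label{thm:sample}
Assume {\bf H1}$(R)$. Let $\varepsilon\in(0,1/2)$ and $n=n_0+d+\lceil\log(R/\varepsilon)\rceil$. One can sample from a law within $\varepsilon$ of $\pi$ in total variation in time
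\[
n^{C\log(2+\log R/\log n)}
\]
and memory $Cd^{1+\delta}\log^4(dR/\varepsilon)$.
\end{theorem}

\begin{proof} See Section 4.4. \end{proof}

\begin{remark}\label{rem:tape}\normalfont
If only queries and memory are counted, as in \cite{WS}, the tape can be removed by Newman's argument \cite{Ne}. An algorithm with $S$ bits of memory distinguishes at most $2^{S2^S}$ oracles and has at most $2^{2^S}$ output events. By Hoeffding's inequality, some list of $CS2^S\varepsilon^{-2}$ tapes reproduces the probabilities of all these events, for all oracles, within $\varepsilon$. A random index into this list takes $O(S+\log(1/\varepsilon))$ bits. The sampler can therefore be realized as a Markov chain whose entire state has $\tilde O(d^{1+\delta})$ bits and whose transitions evaluate $U$ at most once. The transition rule obtained in this way is not explicit.
\end{remark}

\subsection{Strongly log-concave densities}

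\begin{corollary}\label{cor:strong}
Suppose that $U$ is $\mu$-strongly convex, that $\nabla U$ is $L$-Lipschitz, and that $|x^\star|\le\mu^{-1/2}$, with $\mu$ and $L$ known. Let $\kappa=L/\mu$. Then the conclusion of Theorem~\ref{thm:sample} holds with $R=2\kappa^2$.
\end{corollary}

\begin{proof}
Rescale so that $\mu=1$. Then $|\nabla U(0)|\le\kappa$, and so
\[
|x|-(\kappa+1)^2/2\le|x|^2/2-\kappa|x|\le U(x)-U(0)\le\kappa(1+|x|^2).\qedhere
\]
\end{proof}

At fixed accuracy, the time is $\kappa^{o(1)}$ as soon as $\log\kappa/\log(2d)\to\infty$. Table~\ref{tab} compares the three approaches.

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c}
& memory & time\\ \hline
ULA \cite{DM} & $\tilde O(d)$ & $d^{2A+O(1)}$\\
rounding and hit-and-run \cite{LV} & $\tilde O(d^2)$ & $d^{O(1)}$\\
Corollary~\ref{cor:strong} & $\tilde O(d^{1+\delta})$ & $d^{O(\log A)}$
\end{tabular}
\caption{Cost of one sample at fixed accuracy when $\kappa=d^A$ and $2\le A\le d$. The notation $\tilde O$ hides powers of $\log\kappa$.}\label{tab}
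\end{table}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:la}}

After scaling, (a) asks for the determinant of an integer matrix $A'$ of size at most $n$. This determinant has $O(nb)$ bits. Let $q>n$ be a prime. The traces of the first $n$ powers of $A'$ modulo $q$ are obtained by multiplying each coordinate vector repeatedly by $A'$. This stores $O(n)$ residues. Newton's identities then give $\det A'$ modulo $q$. We do this for the first $O(nb)$ primes above $n$, and combine the results one at a time by the Chinese remainder theorem.

The entries of $A^{-1}$ follow from Cramer's rule. Next, let $a_1,a_2,\dots$ be independent vectors, and let $\Delta_j$ be the Gram determinant of the first $j$ of them. The coefficient of $a_i$ in the $j$-th Gram--Schmidt vector is a cofactor of their Gram matrix divided by $(\Delta_{j-1}\Delta_j)^{1/2}$. If $A$ is taken as the Gram matrix, these coefficients form $P$. For (c), apply the same formula to the rows of $A$ followed by the coordinate vectors. Dependent vectors are detected exactly by (a) and skipped.

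\subsection{Proof of Lemma~\ref{lem:walk}}

Let $\Gamma=2(n+D)$ and $\psi(x)=\langle a,x\rangle+\Gamma(\|x\|_K-1)_+$. This function is convex and $(\Gamma+1)$-Lipschitz. Put $Z=\int_Ke^{-\langle a,x\rangle}dx$. For $\lambda\ge1$, a change of variables gives $\int_{\lambda K}e^{-\langle a,x\rangle}dx\le e^{(\lambda-1)\Gamma/2}Z$. Hence
\[
\int_{\R^p}e^{-\psi}=\int_1^\infty\Gamma e^{-\Gamma(\lambda-1)}\int_{\lambda K}e^{-\langle a,x\rangle}\,dx\,d\lambda\le2Z .
\]

Divide $[-D,D]^p$ into cubes of side of order $1/(n\Gamma)$, on each of which $\psi$ varies by at most $1$. Consider the lazy nearest-neighbour Metropolis walk on their centres, with weights $e^{-\psi}$. By \cite{AK}, from any starting point it is within $\eta$ of stationarity after a number of steps polynomial in $n$, $\Gamma D$ and $\log(1/\eta)$.

Run this walk with $\eta=2^{-C\ell}$, and let $y$ be its endpoint. Draw $x$ uniformly in the cube of $y$, and accept it with probability $e^{\psi(y)-\psi(x)-1}\one_K(x)$. At stationarity, the acceptance probability is at least $e^{-2}/2$, and an accepted point has the required law. So $O(\ell)$ attempts suffice. An oracle error $2^{-b}$ changes each transition or acceptance probability by $O(\Gamma2^{-b})$, which is negligible for $b=C(\ell+\log(nD))$. Only $O(1)$ points are stored.

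\subsection{Proof of Proposition~\ref{prop:level}}

We maintain a pair $(x_0,t)$ such that
\begin{equation}\label{eq:inv}
t-V(x_0)\ge h,\qquad K_t-x_0\subset-5n(K_t-x_0).
\end{equation}
Initially $x_0=0$ and $t\in V(0)+[1,2]$, so that $K_t=\B$. One iteration has three parts.

\emph{Rounding.} Let $x^\star$ be a minimizer of $V$. The set $K_t$ contains $x^\star+(h/2)(\B-x^\star)$, which is a ball of radius $h/2$. The symmetric body $S=(K_t-x_0)\cap(x_0-K_t)$ contains $(K_t-x_0)/(5n)$. Therefore
\[
\frac h{10n}\B\subset S\subset2\B .
\]
The gauges of $S$ and $K_t-x_0$ are computed by bisection. Indeed, by convexity and \eqref{eq:inv}, an error $\eta$ in $V$ changes them by a relative amount $O(\eta/h)$. Theorem~\ref{thm:round}, applied to a multiple of $\|\cdot\|_S$, gives $M$ with $|Mx|\le\|x\|_S\le n^2|Mx|$. This yields the inclusions in \eqref{eq:level}.

\emph{Centring.} The centroid $\bar x$ of $K_t$ satisfies the classical inclusion $K_t-\bar x\subset-n(K_t-\bar x)$. Hence $K_t-K_t\subset(n+1)(K_t-\bar x)$, and so $n^{-3}\B\subset M(K_t-\bar x)$. Apply Lemma~\ref{lem:walk} to $n^2M(K_t-x_0)$ and average $n^C$ samples. Except with probability $n^C2^{-\ell}$, this gives $x_1$ with $|M(x_1-\bar x)|\le n^{-3}/3$. Then
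\[
\tfrac23(K_t-\bar x)\subset K_t-x_1\subset\tfrac43(K_t-\bar x),
\]
and thus $K_t-x_1\subset-2n(K_t-x_1)$. In particular $x_1-(x^\star-x_1)/(2n)\in K_t$. By convexity, $\Delta=t-V(x_1)$ satisfies
\[
\Delta\ge\frac{t-V^\star}{2n+1}.
\]

\emph{Lowering the level.} Compute $\hat\Delta\in[0.9\Delta,1.1\Delta]$. If $\hat\Delta\le3h$, then $t-V^\star\le10nh$, and we return $(t,x_0,M)$. Otherwise we continue with $(x_1,t')$, where $t'=t-\hat\Delta/2$. We have $t'-V(x_1)\ge0.45\Delta\ge h$. Convexity gives $0.45(K_t-x_1)\subset K_{t'}-x_1\subset K_t-x_1$. So \eqref{eq:inv} is preserved.

The gap $t-V^\star$ starts below $3$ and stays above $h$. Each iteration multiplies it by at most $1-1/(5n)$. There are thus $O(n\ell)$ iterations.

\subsection{Proof of Theorem~\ref{thm:sample}}

Replace $R$ by $\max(R,n^3)$ and keep $n$ fixed. This changes the stated bounds only through $C$. Take $\ell=\lceil C_1\log(nR/\varepsilon)\rceil$ with $C_1$ a large constant.

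By {\bf H1}$(R)$ and convexity, $U$ is $R^6$-Lipschitz on $4R^2\B$. Apply Proposition~\ref{prop:level} to $V(y)=U(4R^2y)/(4R^8)$ with $h=n/R^8$. In the original variables, with $U^\star=\min U$, we obtain $t$, $x_0$ and $M$ such that
\[
U(x_0)+4n\le t\le U^\star+40n^2\le2R .
\]
The set $K=\{U\le t\}$ lies in $3R^2\B$ by {\bf H1}$(R)$. Hence $n^{-2}\B\subset M(K-x_0)\subset5n\B$.

Consider the convex body
\[
\mathcal C=\{(x,s):x\in K,\ U(x)\le s\le t+2\}.
\]
In the coordinates $(n^2M(x-x_0),\,s-t-1)$, it contains $\B$ and lies in $6n^3\B$. Its gauge is computed by bisection as in Section 4.3. Lemma~\ref{lem:walk} therefore samples from the density proportional to $e^{-s}$ on $\mathcal C$, using $n^C$ evaluations of $U$ and of entries of $M$.

Let $(X,S)$ have density proportional to $e^{-s}\one_{\{U(x)\le s\}}$, so that $X\sim\pi$. The law just sampled is that of $(X,S)$ conditioned on $\mathcal C$. Convexity gives $U((x+x^\star)/2)-U^\star\le(U(x)-U^\star)/2$, and hence $\E e^{(S-U^\star)/2}\le2^{d+1}$. It follows that
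\[
\mathbb P\big((X,S)\notin\mathcal C\big)\le\mathbb P(S>U^\star+4n)\le2^{d+1}e^{-2n}\le\varepsilon/10 .
\]

Finally, we compute the $x$-component to $2\ell$ bits and output the cube of side $2^{-\ell}$ containing the result. On each such cube which meets $K$, the density of $\pi$ varies by a factor at most $\exp(R^6\sqrt d\,2^{-\ell})$. This last step, and all failures of subroutines, thus add at most $\varepsilon/2$ to the error if $C_1$ is large. The bounds on time and memory follow from Theorem~\ref{thm:round}.

\section{Gradients of a convex function near a random minimizer}

We want a point near which the gradients of $f$ span many directions of a given subspace. A typical point will not do, since $f$ may be affine around it. A point of large averaged curvature need not do either, since the curvature may lie on a set which random probes miss. We therefore draw the probes first, and then choose the point as a function of them.

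\medskip\noindent\textbf{G1}. \emph{$f$ is a norm on $\R^p$, $p\le n$, with $f\le|\cdot|$, and $\rho\ge n^{100}$. The subspace $W$ has dimension $k\ge1$ and carries a Euclidean norm $\|\cdot\|_W$ such that}
\[
|w|/\rho\le\|w\|_W\le f(w)\le4n^2\|w\|_W\qquad\text{for all }w\in W .
\]

Let $m=n^{50}$. We use the following independent random variables:
\begin{itemize}
\item $u_1,\dots,u_m\in\R^p$, with independent coordinates of density proportional to $e^{-|s|/n}$;
\item $z_{ij}$, for $1\le i\le m$ and $0\le j\le m$, uniform on $[-\rho^{-5},\rho^{-5}]^p$;
\item a linear form $v$ on $W$, whose coefficients in a $\|\cdot\|_W$-orthonormal basis are independent and uniform on $[-1/(2n),1/(2n)]$.
\end{itemize}
Note that $|v(w)|\le f(w)/2$. Let $x^\star$ be the minimizer over $W$ of
\begin{equation}\label{eq:F}
F(x)=\frac1m\sum_{i=1}^mf(x+u_i)+\frac{\rho^{-5}}2|x|^2-v(x).
\end{equation}
For $1\le i,j\le m$, define the probes and their projected gradients by
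\[
y_{ij}(x)=x+u_i+z_{ij}-z_{i0},\qquad g_{ij}(x)=\Pi_W\nabla f(y_{ij}(x)).
\]
Since $x^\star$ does not depend on the $z_{ij}$, the gradients $g_{ij}(x^\star)$ exist almost surely. We call a family of vectors of $W$ \emph{$\eta$-flat} if all its members are within distance $\eta$ of a common subspace of $W$ of dimension less than $k/10$.

\begin{theorem}\label{thm:rank}
Assume {\bf G1}. With probability at least $3/4$, we have $|x^\star|\le\rho^3$ and the family $(g_{ij}(x^\star))$ is not $\rho^{-6}$-flat.
\end{theorem}

The proof rests on two lemmas. The first says that points whose probes see no slope in a direction carry little of the curvature in that direction.

\begin{lemma}\label{lem:line}
Let $\psi$ be a smooth, convex and $1$-Lipschitz function on $\R^p$. Let $u$ have a density $\phi$ whose logarithm is $1$-Lipschitz. Let $z_0,\dots,z_m$ be i.i.d., independent of $u$, with $|z_j|\le r\le1$. For a unit vector $\xi$ and $\eta>0$, let $\mathcal E$ be the event that $|\partial_\xi\psi(u+z_j-z_0)|\le\eta$ for all $1\le j\le m$. Then
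\[
\E\big[\partial_\xi^2\psi(u)\one_{\mathcal E}\big]\le C\eta+\frac Cm\Big(\E\big[\partial_\xi^2\psi(u)\big]+r\Big).
\]
\end{lemma}

\begin{proof}
Write $u-z_0=y+t\xi$ with $y\perp\xi$. For fixed $y$, put
\[
h_j(t)=\partial_\xi\psi(y+z_j+t\xi),\qquad h_*(t)=\partial_\xi\psi(y+t\xi).
\]
These functions are nondecreasing, and $h_0,\dots,h_m$ are i.i.d. The quantity to be bounded equals
\[
\int_{\xi^\perp}\E\int_\R\phi(y+z_0+t\xi)\,h_0'(t)\,\chi(t)\,dt\,dy,
\]
where $\chi(t)$ is the indicator that $|h_j(t)|\le\eta$ for all $j\ge1$.

Fix an integer $a$. The integral $I_a=\int_a^{a+1}h_0'\chi$ is at most the length of the set of levels $s=h_0(t)$ with $t\in[a,a+1]$ and $\chi(t)=1$. By convexity and the Lipschitz bound,
\[
h_0(a+1)\le\psi(y+z_0+(a+2)\xi)-\psi(y+z_0+(a+1)\xi)\le h_*(a+2)+2r .
\]
Similarly $h_0(a)\ge h_*(a-1)-2r$. So these levels lie in a deterministic interval.

If a level $s>\eta$ belongs to the set, then $h_0(t)\ge s>\max_{j\ne0}h_j(t)$ for some $t$. By monotonicity, this can hold for at most one of the $m+1$ indices in the role of $0$. By symmetry it has probability at most $1/(m+1)$. The same argument applies to $s<-\eta$. Hence
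\[
\E I_a\le2\eta+\frac1m\Big(\int_{a-1}^{a+2}h_*'(t)\,dt+4r\Big).
\]
The density $\phi$ varies by a bounded factor within distance $3$ of $y+a\xi$. Multiplying by $\phi(y+a\xi)$, summing over $a$ and integrating over $y$ gives the claim.
\end{proof}

The \emph{mixed discriminant} $\mathsf D(H_1,\dots,H_k)$ of symmetric $k\times k$ matrices is the symmetric multilinear form with $\mathsf D(H,\dots,H)=\det H$. It is nonnegative on positive semidefinite matrices \cite{Ba}. We write $H[q]$ for $q$ copies of $H$.

\begin{lemma}\label{lem:mixed}
\begin{enumerate}
\item[(a)] Let $\psi_1,\dots,\psi_k$ be smooth and strongly convex on a convex set $\Omega\subset\R^k$, with all first partial derivatives bounded by $5n^2$ in absolute value. Then
\[
\int_\Omega\mathsf D(\nabla^2\psi_1,\dots,\nabla^2\psi_k)\le(28n^2)^k .
\]
\item[(b)] Let $0\preceq\tilde H\preceq\hat H$ with $\hat H$ positive definite, and let $\omega\le1$. Suppose that $\tilde H\le\omega\hat H$, as quadratic forms, on a subspace of codimension $j\le q$. Then, for positive semidefinite $P_1,\dots,P_{k-q}$,
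\[
\mathsf D(\tilde H[q],P_1,\dots,P_{k-q})\le\omega^{q-j}\,\mathsf D(\hat H[q],P_1,\dots,P_{k-q}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\psi=\sum_i\psi_i$. By multilinearity and nonnegativity, the integrand is at most $\det(\nabla^2\psi)/k!$. The map $\nabla\psi$ is injective and takes values in a cube of side $10n^2k$. So the integral is at most $(10n^2k)^k/k!\le(28n^2)^k$.

(b) By multilinearity we may assume that $P_i=a_ia_i^\top$. If the $a_i$ are dependent, both sides vanish. Otherwise let $E$ be the $q$-dimensional subspace orthogonal to them. Up to a constant, $\mathsf D(H[q],P_1,\dots,P_{k-q})$ is the coefficient of $t_1\cdots t_{k-q}$ in $\det(H+\sum_it_ia_ia_i^\top)$. In coordinates where the $a_i$ are basis vectors, this coefficient is seen to be a positive multiple of $\det(H|_E)$, with a factor independent of $H$. The eigenvalues of $\tilde H|_E$ relative to $\hat H|_E$ are all at most $1$, and at least $q-j$ of them are at most $\omega$.
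\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

\emph{Step 1: localization and smoothing.}
Let $\bar u=m^{-1}\sum_i|u_i|$. Then
\[
f(x^\star)/2-\bar u\le F(x^\star)\le F(0)\le\bar u,
\]
so $|x^\star|\le4\rho\bar u$. Since $\E\bar u\le2n^2$, we have $|x^\star|\le\rho^3/2$ with probability at least $7/8$.

Replace $f$ by its convolution $\psi$ with a smooth probability density supported in a small ball. The gradients of $\psi$ still lie in the dual unit ball of $f$. As the radius tends to $0$, the minimizer of \eqref{eq:F} converges to $x^\star$, by strong convexity. The gradients at the probes converge almost surely, since $f$ is almost surely differentiable at the limiting probes.

Let $\Omega=\{x\in W:|x|\le\rho^3\}$. By Fatou's lemma, it suffices to prove that, with $\psi$ in place of $f$,
\begin{equation}\label{eq:goal}
\mathbb P\big(x^\star\in\Omega\text{ and }\mathcal F(x^\star)\big)\le1/8,
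\end{equation}
where $\mathcal F(x)$ is the event that $(g_{ij}(x))$ is $2\rho^{-6}$-flat.

\medskip\emph{Step 2: the law of the minimizer.}
We use $\|\cdot\|_W$-orthonormal coordinates for integrals and determinants on $W$. Define on $W$ the functions
\[
\psi_i(x)=\psi(x+u_i)+\frac{\rho^{-5}}2|x|^2,\qquad
\hat\psi(x)=\E\psi(x+u_1)+\frac{\rho^{-4}}2|x|^2,
\]
and let $H_i(x)$ and $\hat H(x)$ be their Hessians. By {\bf G1}, their partial derivatives on $\Omega$ are bounded by $4n^2+1$. So Lemma~\ref{lem:mixed}(a) applies to any $k$ of them, repetitions allowed.

The minimizer solves $m^{-1}\sum_i\nabla\psi_i(x)=v$, and the left-hand side is a diffeomorphism. The density of $v$ is at most $n^k$. By a change of variables, the probability in \eqref{eq:goal} is at most
\begin{equation}\label{eq:kr}
n^k\int_\Omega\E\Big[\one_{\mathcal F(x)}\det\Big(\frac1m\sum_iH_i(x)\Big)\Big]dx
=\frac{n^k}{m^k}\sum_{\iota\in\{1,\dots,m\}^k}\mathcal I(\iota),
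\end{equation}
where
\[
\mathcal I(\iota)=\int_\Omega\E\big[\one_{\mathcal F(x)}\mathsf D(H_{\iota_1}(x),\dots,H_{\iota_k}(x))\big]dx\le(28n^2)^k .
\]

Call a position $a$ a \emph{repeat} if $\iota_a\in\{\iota_1,\dots,\iota_{a-1}\}$. The proportion of tuples with at least $k/10$ repeats is at most $2^k(n/m)^{k/10}$. They contribute at most $(56n^{-1.9})^k$ to \eqref{eq:kr}. In every other tuple, more than $4k/5$ indices occur exactly once. Fix such a tuple.

\medskip\emph{Step 3: a few probes determine the flat subspace.}
Suppose that $\mathcal F(x)$ holds, with subspace $A_0$. Among the projections of the $g_{ij}(x)$ onto $A_0$, choose a basis of their span with maximal volume. By Cramer's rule, every projection is a combination of this basis with coefficients in $[-1,1]$. Hence every $g_{ij}(x)$ is within $2(k+1)\rho^{-6}\le\rho^{-5}$ of the span of the corresponding chosen gradients.

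For a set $\Lambda$ of fewer than $k/10$ pairs $(i,j)$, let
\[
A_\Lambda(x)=\operatorname{span}\{g_{ij}(x):(i,j)\in\Lambda\}.
\]
Let $\mathcal E_i^\Lambda(x)$ be the event that $g_{i1}(x),\dots,g_{im}(x)$ are all within $\rho^{-5}$ of $A_\Lambda(x)$. We have shown that
\[
\mathcal F(x)\subset\bigcup_\Lambda\bigcap_i\mathcal E_i^\Lambda(x).
\]
There are at most $(2m^2)^{k/10}$ sets $\Lambda$.

\medskip\emph{Step 4: integrating out the other indices.}
Fix $\Lambda$ and $x$. Call an index $i$ \emph{free} if it occurs exactly once in $\iota$ and is not the first entry of a pair in $\Lambda$. The number $q$ of free indices exceeds $7k/10$. Condition on $(u_i,z_{i0},\dots,z_{im})$ for all indices $i$ which are not free. This fixes $A=A_\Lambda(x)$. The matrices $H_i(x)\one_{\mathcal E_i^\Lambda(x)}$ with $i$ free are then independent, with a common expectation $\tilde H\preceq\hat H(x)$.

Let $\xi\in W$ be a unit vector orthogonal to $A$. On $\mathcal E_i^\Lambda(x)$, we have $|\partial_\xi\psi(y_{ij}(x))|\le\rho^{-5}$ for all $j$. Apply Lemma~\ref{lem:line} to $\psi(x+\cdot)$ with $r=\rho^{-4}$ and $\eta=\rho^{-5}$. Since $\rho^{-5}\le r/m$, it shows that $\tilde H\le(C/m)\hat H(x)$ on $W\cap A^\perp$. This subspace has codimension less than $k/10$ in $W$.

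Let $P_1,\dots,P_{k-q}$ be the Hessians $H_{\iota_a}(x)$ at the positions whose index is not free. By multilinearity, the conditional expectation of
\[
\mathsf D(H_{\iota_1}(x),\dots,H_{\iota_k}(x))\prod_{i\text{ free}}\one_{\mathcal E_i^\Lambda(x)}
\]
equals $\mathsf D(\tilde H[q],P_1,\dots,P_{k-q})$. By Lemma~\ref{lem:mixed}(b), this is at most
\[
(C/m)^{3k/5}\,\mathsf D(\hat H(x)[q],P_1,\dots,P_{k-q}).
\]
The last expression no longer involves $A$. Integrating it over $\Omega$ with Lemma~\ref{lem:mixed}(a) and summing over $\Lambda$, we get
\[
\mathcal I(\iota)\le(2m^2)^{k/10}(C/m)^{3k/5}(28n^2)^k\le(Cn^{-18})^k .
\]
So \eqref{eq:kr} is at most $(56n^{-1.9})^k+(Cn^{-17})^k$. This is below $1/8$ for $n\ge n_0$, which proves \eqref{eq:goal}.

\subsection{Proof of Proposition~\ref{prop:split}}

We start with a selection lemma in the spirit of \cite{GE}. For a set $I$ of independent vectors, $\vol(I)$ is the square root of their Gram determinant, and $\vol(\emptyset)=1$. For $\theta\in(0,1)$, put $\Phi_\theta(I)=\vol(I)\,\theta^{-|I|}$.

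\begin{lemma}\label{lem:select}
Consider the rows of a dyadic matrix with at most $n$ rows and columns, each row having norm at most $2$. Let $\theta\ge2^{-C\ell}$, and let $I_0$ be a set of rows with $\Phi_\theta(I_0)\ge1$. In time $n^C$ one can find a set of rows $I$ such that:
\begin{enumerate}
\item[(a)] $\Phi_\theta(I)\ge\Phi_\theta(I_0)$;
\item[(b)] every row is within $2\theta$ of the span of $I$;
\item[(c)] the matrix $G_I$ formed by the rows in $I$ satisfies $G_IG_I^\top\succeq\theta^2/(4n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from $I_0$. As long as possible, either add a row at distance more than $2\theta$ from the current span, or remove a row at distance less than $\theta/2$ from the span of the other selected rows. These tests are ratios of Gram determinants, so Lemma~\ref{lem:la} applies. Each move at least doubles $\Phi_\theta$, and $\Phi_\theta\le(2/\theta)^n$. So the process stops after $O(n\ell)$ moves, and (a) and (b) hold. The diagonal entries of $(G_IG_I^\top)^{-1}$ are the inverse squared distances of each selected row to the span of the others. Its trace is thus at most $4n/\theta^2$, which gives (c).
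\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $\theta=\rho^{-7}$. We maintain a set $I$ of dyadic vectors, initially empty, which satisfies Lemma~\ref{lem:select}(c). Each $g\in I$ is within $1/R$ of a gradient of $f$. By {\bf L1}$(R)$ it therefore satisfies $|\langle g,x\rangle|\le2f(x)$ for all $x$. Let $N=\ker G_I$. Then
\[
\frac{\theta}{2\sqrt n}\dist(x,N)\le|G_Ix|\le2\sqrt n\,f(x).
\]
This gives the first inequality of \eqref{eq:split} at all times. It also shows that $f\ge|\cdot|/\rho^8$ on $N^\perp$. Hence
\begin{equation}\label{eq:pot}
|I|\le s_0,\qquad\Phi_\theta(I)\le(2\rho^7)^{s_0}.
\end{equation}
We repeat the following trial at most $n^3$ times, and stop at once if $N=\{0\}$.

\medskip\emph{Finding the remaining directions.}
The norm $f'=\max(f,|\cdot|/\rho^2)$ on $N$, written in the orthonormal basis given by Lemma~\ref{lem:la}, satisfies {\bf L1}$(\rho^2)$. Apply Theorem~\ref{thm:round} to it, halve the resulting matrix, and truncate its entries. This gives a dyadic matrix $M$ with
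\[
|Mx|\le f'(x)\le4n^2|Mx| .
\]
Apply Lemma~\ref{lem:select} to the columns of $M$, with threshold $n/\rho$ and $I_0=\emptyset$. Let $W\subset N$ be spanned by the basis vectors which correspond to the selected columns, and let $k=\dim W$.

By part (c) of that lemma, $|Mw|\ge|w|/\rho$ on $W$. So $f'=f$ on $W$. If $k\ge1$, then {\bf G1} holds with $\|w\|_W=|Mw|$.

The kernel of $\Pi_{MW}M$ has codimension at most $k$ in $N$. By part (b), every nonzero $x$ in this kernel satisfies
\[
f(x)\le4n^2|Mx|\le8n^{7/2}|x|/\rho<|x|/\sqrt\rho .
\]
Therefore $s(f|_N,\sqrt\rho)\le k$. If $k\le n^{-\delta}s_0$, we return $N$, and \eqref{eq:split} holds.

\medskip\emph{Finding the point.}
Otherwise, assign unused parts of the tape to the variables $u_i$, $z_{ij}$ and $v$. Compute $v$ from $M$ with Lemma~\ref{lem:la}, store it to $C\ell$ bits, and discard $M$. The function $F$ of \eqref{eq:F} can now be evaluated in time $n^C$. It is $\rho^{-5}$-strongly convex, and it is $2$-Lipschitz on the ball of radius $\rho^3$ in $W$.

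Apply Proposition~\ref{prop:level} to $y\mapsto F(\rho^3y)/(2\rho^3)$ with $h=\rho^{-21}$. Its recursive calls satisfy {\bf L1}$(\rho^{22})$. We obtain a point $\hat x$ which minimizes $F$ over this ball within $20n\rho^{-18}$. We store $\hat x$ as a vector of $\R^p$, with $C\ell$ bits per coordinate. If $|x^\star|\le\rho^3$, strong convexity gives $|\hat x-x^\star|\le\rho^{-6}$, including the effect of truncating $v$ and $\hat x$.

Neither $\hat x$ nor $x^\star$ depends on the $z_{ij}$. Replacing $x^\star$ by $\hat x$ in the probes amounts to shifting each $z_{i0}$. When $|\hat x-x^\star|\le\rho^{-6}$, this changes the conditional law of the probes by at most $mn/\rho$ in total variation. By Theorem~\ref{thm:rank}, with conditional probability at least $1/2$ given the past, either a subroutine fails or $(g_{ij}(\hat x))$ is not $\rho^{-6}$-flat.

\medskip\emph{Computing the gradients.}
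At a probe $y$, we replace $\partial_af(y)$ by $(f(y+\eta e_a)-f(y))/\eta$. By convexity, the error lies between $0$ and $\partial_af(y+\eta e_a)-\partial_af(y)$. Given all other variables, $y_a$ is uniform on an interval of length $2\rho^{-5}$. The expected error is thus at most $\eta\rho^5$.

Take $\eta=2^{-C\ell}$, and evaluate the quotients at a fixed, sufficiently high precision of $O(\ell)$ bits. This defines dyadic vectors $\hat g_{ij}\in\R^p$. Except with probability $2^{-\ell}$, each of them is within $1/R$ of $\nabla f(y_{ij}(\hat x))$. Each can be recomputed in time $n^C$ from $\hat x$, a tape address and the pair $(i,j)$.

\medskip\emph{Updating $I$.}
As long as some $\hat g_{ij}$ is at distance more than $\rho^{-6}/2$ from the span of $I$, add it to $I$. If fewer than $k/10$ vectors are added, undo the additions and discard $\hat x$. Otherwise call the trial successful, keep $\hat x$, and apply Lemma~\ref{lem:select} to $I$, starting from $I$ itself, to restore property (c).

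Suppose that the trial is unsuccessful. The old members of $I$ are orthogonal to $W$. Projecting onto $W$ thus shows that $(\Pi_W\hat g_{ij})$ is $\rho^{-6}/2$-flat. Then $(g_{ij}(\hat x))$ is $\rho^{-6}$-flat. So each trial which does not return is successful, or contains a failure, with conditional probability at least $1/2$.

\medskip\emph{Termination and cost.}
Each added vector multiplies $\Phi_\theta(I)$ by at least $\rho/2$. A successful trial adds at least $k/10>n^{-\delta}s_0/10$ vectors. By \eqref{eq:pot}, the number of successful trials is at most
\[
10n^\delta\,\frac{\log(2\rho^7)}{\log(\rho/2)}\le80n^\delta .
\]
Since $\ell\le n^2$, the probability that $n^3$ trials pass with neither a return nor a failure is at most $2^{-\ell}$.

The set $I$ is described by at most $80n^\delta$ points $\hat x$, their tape addresses, and at most $n$ triples of indices. This takes $Cn^{1+\delta}\ell$ bits. Each member of $I$ is recomputed directly from this description and the oracle for $f$, with no reference to the earlier subspaces or matrices. Lemma~\ref{lem:la} then gives (a). Statements (b) and (c) follow from the description of a trial and Proposition~\ref{prop:level}.
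\end{proof}

\end{document}
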